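\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{cor}{Corollary}
\newtheorem{prop}[cor]{Proposition}
\newtheorem{thm}[cor]{Theorem}
\numberwithin{cor}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}

\title[Liouville Theorems and the Harnack Inequality]{Liouville Theorems and the Harnack Inequality for Diffusions in Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
This paper develops a large-scale regularity theory for stationary diffusions whose drift has no special structure. If the smoothed exit laws from large balls converge almost surely to harmonic measure, then the solutions of each polynomial order of growth form a space of the same dimension as for the Laplacian. No rate, mixing condition or invariant measure is required. For the isotropic perturbations of Brownian motion of Sznitman and Zeitouni \cite{SZ}, it is further shown that $C^{k,1}$-estimates of every order and the Harnack inequality hold above a random scale with stretched exponential tails. Finally, the unsmoothed exit law of these diffusions is shown to depend upon the starting point, asymptotically, through the classical Poisson kernel.
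\end{abstract}

\section{Introduction}

The aim of this paper is to describe, on large scales, the solutions of
\begin{equation}\label{eq}
\frac{1}{2}\tr(A(x,\omega)D^2u)+b(x,\omega)\cdot Du=0,
\end{equation}
where the coefficients are stationary, ergodic, bounded and Lipschitz and $A$ is uniformly elliptic. The drift is not assumed to be a gradient or to be divergence free. After rescaling a ball of radius $R$ to unit size the drift has order $R$, and the estimates of De Giorgi--Nash--Moser and Krylov--Safonov give nothing uniform in $R$. It is therefore not clear, even when (\ref{eq}) homogenizes, that its solutions are regular on large scales.

The first result shows that homogenization alone suffices to count the solutions of polynomial growth. The hypothesis is that, almost surely and for every harmonic polynomial $p$, the solution $u_R$ of (\ref{eq}) in $B_R$ with boundary values $p(\cdot/R)$ satisfies
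\begin{equation}\label{hom}
\lim_{R\to\infty}\;\sup_{x\in B_R}\abs{u_R(x)-p(x/R)}=0.
\end{equation}
Write $\norm{u}_r=\sup_{B_r}\abs{u}$, let $\cP_k$ be the space of harmonic polynomials of degree at most $k$, and let $\cH_k=\cH_k(\omega)$ be the space of solutions on $\R^d$ with $\norm{u}_R=O(R^{k+1/2})$.

\begin{thm}\label{main1}
Let $d\geq2$ and assume (\ref{hom}). Almost surely, for every integer $k\geq 0$ and every $\alpha\in(0,1)$, the solutions on $\R^d$ with $\norm{u}_R=O(R^{k+\alpha})$ are exactly the elements of $\cH_k$, and
$$\dim\cH_k=\dim\cP_k.$$
Furthermore, there exist $C=C(d,k,\alpha)$ and $R_0=R_0(\omega,k,\alpha)<\infty$ such that every solution $u$ in $B_R$ admits $\phi\in\cH_k$ with
$$\norm{u-\phi}_r\leq C(r/R)^{k+\alpha}\norm{u}_R\;\;\textrm{for all}\;\;R_0\leq r\leq R.$$
\end{thm}

The remaining results concern the diffusions of Sznitman and Zeitouni \cite{SZ}, the continuous counterpart of the walks of Bricmont and Kupiainen \cite{BK}. Here $d\geq 3$ and the environment is a small, isotropic perturbation of Brownian motion with finite range dependence, see (\ref{iso}). In this setting (\ref{hom}) is a theorem of Fehrman \cite{F}, so that nothing below is conditional.

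\begin{thm}\label{main2}
Assume (\ref{iso}). There exist $\sigma\in(0,1)$, $C>0$ and a random variable $\cX\geq1$ with
\begin{equation}\label{tail}
\mathbb{P}(\cX>t)\leq C\exp(-t^\sigma)
\end{equation}
such that, almost surely, the following statements hold for every $k\geq 0$.
\begin{enumerate}
\item Every $\phi\in\cH_k$ satisfies $\norm{\phi-p}_R=O(R^{k-\sigma})$ for a unique homogeneous harmonic polynomial $p$ of degree $k$, possibly zero, and every such $p$ occurs.
\item Every solution $u$ in $B_R$ admits $\phi\in\cH_k$ such that, for a deterministic $C_k$,
$$\norm{u-\phi}_r\leq C_k(r/R)^{k+1}\norm{u}_R\;\;\textrm{for all}\;\;\cX\leq r\leq R.$$
In particular, every solution on $\R^d$ with $\norm{u}_R=o(R^{k+1})$ belongs to $\cH_k$.
\end{enumerate}
\end{thm}

The case $k=0$ is a large-scale Lipschitz estimate. The case $k=1$ provides correctors with stationary gradients, see Corollary \ref{corrector}. For the final theorem, let $\pi_R(x,\cdot)$ be the exit law from $B_R$ of the diffusion beginning from $x$, and let $\Gamma(x,z)=(1-\abs{x}^2)\abs{x-z}^{-d}$ be the Poisson kernel of the unit ball.

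\begin{thm}\label{main3}
Assume (\ref{iso}). There exist $C>0$ and $\cX$ as in (\ref{tail}) such that, for every $R\geq\cX$, every nonnegative solution in $B_R$ satisfies
\begin{equation}\label{harnack}
\sup_{B_{R/2}}u\leq C\inf_{B_{R/2}}u.
\end{equation}
In particular, nonnegative solutions on $\R^d$ are almost surely constant. Furthermore, almost surely and for every $t\in(0,1)$, as $R\to\infty$,
\begin{equation}\label{poisson}
\pi_R(x,E)=(1+o(1))\int_E\Gamma(x/R,z/R)\,\pi_R(0,dz),
\end{equation}
uniformly over $\abs{x}\leq tR$ and all Borel sets $E\subset\partial B_R$.
\end{thm}

The sets $E$ in (\ref{poisson}) may be microscopic and may depend upon the environment. It follows that the constant in (\ref{harnack}) is asymptotically at most $3^d$, which is its optimal value for the Laplacian.

The proofs are based upon the idea of \cite{F}. There, a weak comparison with Brownian motion over a mesoscopic step is turned into a coupling by Kantorovich--Rubinstein duality, and boundary barriers are replaced by exits from a slightly inflated domain. In Section \ref{coupling}, the same kind of comparison is used to couple two copies of the diffusion with each other. Such a coupling only brings the copies close. To make them meet, it must be repeated down to the unit scale, where most large boxes contain atypical regions and the errors are not summable.

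This difficulty is resolved in Section \ref{oscillation}. The copies are given two attempts to meet at each scale. This produces a \emph{linear} recursion for the probability of success, with a gain greater than one, for which a positive density of typical points is enough. Section \ref{traps} then uses the inflated domains of \cite{F} to carry the process across the boundary, and treats traps in the same way, at a cost given by their diameter rather than by the time spent inside them. This is the source of the tail (\ref{tail}). The exponent $\sigma$ is small, and no claim of optimality is made for it.

Liouville theorems of every order were obtained for periodic operators by Avellaneda and Lin \cite{AvL}. For random operators in divergence form, large-scale regularity was developed by Armstrong and Smart \cite{AS}, Gloria, Neukamm and Otto \cite{GNO}, Fischer and Otto \cite{FO} and Armstrong, Kuusi and Mourrat \cite{AKM}. Armstrong and Lin \cite{AL} treated the case $b=0$. For percolation clusters, the dimension problem was raised by Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY} and solved by Armstrong and Dario \cite{AD}. Berger, Cohen, Deuschel and Guo \cite{BCDG} proved a Harnack inequality for degenerate balanced walks, also by way of a coupling. Each of these works has an energy or martingale structure at its disposal.

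For the diffusions of \cite{SZ}, the closest earlier result appears to be that of Fehrman \cite{F2}, who proved by the entropy method that strictly sublinear solutions are constant. It does not reach linear growth or nonnegative solutions. The exceptional probabilities in \cite{SZ,F} are polynomial. For the discrete model, Bolthausen and Zeitouni \cite{BZ} and Baur \cite{Baur} control exit laws outside events of probability $\exp(-(\log R)^2)$.

Three further ideas are borrowed. The cone argument of Section \ref{liouville} is a variant of the three-circle method, see Xu \cite{Xu}. The decay of the excess follows the scheme of \cite{AvL,FO,AKM}. And, the doubling argument of Section \ref{section_harnack} is that of Fabes and Stroock \cite{FS}, stopped at a mesoscopic scale as in \cite{BCDG}.

The paper is organized as follows. Section \ref{prelim} contains the assumptions. The coupling is constructed in Section \ref{coupling} and is used in Section \ref{oscillation} to control the oscillation of solutions. Theorem \ref{main1} is proven in Section \ref{liouville}. Section \ref{traps} contains the probabilistic estimate for the exit laws, and Theorems \ref{main2} and \ref{main3} are proven in Sections \ref{quant} and \ref{section_harnack}.

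\section{Preliminaries}\label{prelim}

\subsection{Notation}

The open ball of radius $r$ about $x$ is $B_r(x)$, and $B_r=B_r(0)$. A \emph{solution in a ball} is a classical solution of (\ref{eq}) which is continuous up to the boundary, and the word \emph{harmonic} always refers to the Laplacian. The diffusion associated to (\ref{eq}) is $X_t$, its quenched law and expectation are $P_x$ and $E_x$, and $\tau_B$ is its exit time from $B$. The constants $C$ and $c$ are deterministic and may change from line to line.

\subsection{The Random Environment}

The space $(\Omega,\mathcal{F},\mathbb{P})$ carries an ergodic group $\{\theta_y\}_{y\in\R^d}$ of measure-preserving transformations, and the coefficients are jointly measurable. The steady assumption is that, for some $\nu>1$,
\begin{equation}\label{steady}
(A,b)(x+y,\omega)=(A,b)(x,\theta_y\omega),\quad \nu^{-1}I\leq A\leq\nu I,\quad \abs{b}\leq C,\quad \mathrm{Lip}(A)+\mathrm{Lip}(b)\leq C.
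\end{equation}
The environment has \emph{finite range dependence} if the restrictions of $(A,b)$ to any two sets at a distance larger than a fixed constant are independent. It is \emph{isotropic} if, for every orthogonal $O$ preserving the coordinate axes, the fields $(A(O\,\cdot),b(O\,\cdot))$ and $(OA(\cdot)O^t,Ob(\cdot))$ have the same law. The setting of \cite{SZ} is that, for the constant $\eta_0>0$ of Theorem \ref{sz},
\begin{equation}\label{iso}
d\geq 3,\;\textrm{(\ref{steady}), finite range dependence, isotropy and}\;\abs{A-I},\abs{b}\leq\eta_0.
\end{equation}

\subsection{A Remark on Local Estimates}

On the unit scale the classical theory applies with deterministic constants, see \cite[Chapters~6 and 8]{GT}. In particular, solutions satisfy interior Schauder estimates. Chaining the Harnack inequality shows that, for $r\geq 1$, a nonnegative solution in $B_{r+1}(x)$ satisfies
\begin{equation}\label{localharnack}
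\sup_{B_r(x)}u\leq e^{Cr}\inf_{B_r(x)}u.
\end{equation}
The Carleson estimate \cite{BCN} states that, if $R\geq10$, $p\in\partial B_R$ and a nonnegative solution in $B_R$ vanishes on $\partial B_R\cap B_4(p)$, then
\begin{equation}\label{carleson}
\sup_{B_R\cap B_2(p)}u\leq Cu((1-2/R)p).
\end{equation}

\subsection{The Distance Between Exit Laws}

For a ball $B$, let $h_{B,f}$ be the harmonic function in $B$ with boundary values $f$, and define
$$\cE(z,r)=\frac1r\sup\left\{\,\abs{E_yf(X_{\tau_B})-h_{B,f}(y)}\;:\;B\subset B_r(z)\;\textrm{a ball},\;y\in B,\;\mathrm{Lip}(f)\leq1\,\right\}.$$
Thus $r\cE(z,r)$ is the largest Kantorovich--Rubinstein distance between an exit law and its Brownian counterpart. Suprema of this kind may be restricted to countable sets by continuity, and are therefore measurable. The field $\cE(\cdot,r)$ is stationary, and
\begin{equation}\label{mono}
r'\cE(z',r')\leq r\cE(z,r)\;\;\textrm{whenever}\;\;B_{r'}(z')\subset B_r(z).
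\end{equation}

\begin{prop}\label{Ezero}
Assume (\ref{steady}) and (\ref{hom}). Almost surely, $\cE(0,r)\to0$ as $r\to\infty$.
\end{prop}

\begin{proof}
Otherwise there are $r_n\to\infty$, balls $B^n\subset B_{r_n}$ and $y_n\in B^n$ for which the two exit laws are at distance at least $cr_n$. The radius of $B^n$ is then at least $cr_n/2$. Rescale by $r_n$ and pass to a subsequence along which the balls converge to a ball $B$, the starting points to $y\in\overline{B}$, and the exit laws of the diffusion to a measure $m$ on $\partial B$.

For a harmonic polynomial $p$, optional stopping gives $u_{r_n}(y_n)=E_{y_n}u_{r_n}(X_{\tau_{B^n}})$, and hence $\int p\,dm=p(y)$ by (\ref{hom}). Since harmonic polynomials are dense in $C(\partial B)$, the measure $m$ is the harmonic measure from $y$. This is also the limit of the Brownian exit laws, a contradiction.
\end{proof}

\section{The Smoothed Coupling}\label{coupling}

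Let $M_sg(z)$ be the average of $g$ over the annulus $\{s/2<\abs{w-z}<s\}$. Fix a Lipschitz probability density $\psi$ supported in $B_1$, and write $\psi_\ell=\ell^{-d}\psi(\cdot/\ell)$. For a solution with values in $[0,1]$, define
$$F_\ell(w)=1-\osc_{B_\ell(w)}u.$$
The following proposition transfers a lower bound for $F$ from a small scale to a large one. It is essential that the error is multiplicative, since the bound being transferred may be arbitrarily small.

\begin{prop}\label{couple}
Assume (\ref{steady}). There exist $K\geq 32$ and $\delta_0>0$, depending only upon $d$, with the following property. Let $0<\ell\leq r/K$ and $s=Kr/4$, and suppose that $(r/\ell)^{d+1}\cE(z,2s)\leq\delta_0$. Then every solution $0\leq u\leq1$ in $B_{2s}(z)$ satisfies
$$F_r(z)\geq\tfrac{19}{20}M_sF_\ell(z).$$
\end{prop}

\begin{proof}
Take $z=0$. Let $S=\{s/2<\abs{w}<s\}$ and $S'=\{s/2-\ell<\abs{w}<s+\ell\}$. Let $\varrho$ be the norm of a uniform point of $S'$ and let $\xi$ have density $\psi_\ell$, both independent of each other and of the diffusion. For $y\in B_r$, let $Y$ be the exit point from $B_\varrho$ of the diffusion beginning from $y$, so that $u(y)=Eu(Y)$.

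Since $\abs{y}/\varrho\leq16/K$, the Poisson formula shows that the corresponding Brownian exit point has a density on $S'$ which is at least $(1-C/K)\abs{S'}^{-1}\geq(1-C/K)\abs{S}^{-1}$. For $w\in S$, the function $\psi_\ell(w-\cdot)$ is supported in $S'$ and has Lipschitz constant $C\ell^{-d-1}$. The density of $Y+\xi$ at $w$ therefore satisfies
$$E\psi_\ell(w-Y)\geq\frac{1-C/K}{\abs{S}}-C\ell^{-d-1}s\,\cE(0,2s)\geq\frac{1-C/K-CK^{d+1}\delta_0}{\abs{S}}\geq\frac{19}{20\abs{S}},$$
after choosing first $K$ large and then $\delta_0$ small.

The same bound holds for the pair $(Y',\xi')$ associated to a second point $y'\in B_r$. The two pairs can therefore be coupled so that, on an event of probability $\frac{19}{20}$, the sums $Y+\xi$ and $Y'+\xi'$ are equal to a common point $w$ which is conditionally uniform on $S$. On this event $Y,Y'\in B_\ell(w)$. Hence
$$1-\abs{u(y)-u(y')}\geq E\left(1-\abs{u(Y)-u(Y')}\right)\geq\tfrac{19}{20}M_sF_\ell(0),$$
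and the claim follows by taking the infimum over $y$ and $y'$.
\end{proof}

\section{The Decay of Oscillation}\label{oscillation}

Henceforth $K$ and $\delta_0$ are fixed. Define
$$q(z,r)=1-\sup\Big\{\osc_{B_r(z)}u\;:\;u\;\textrm{a solution in}\;B_{Kr}(z)\;\textrm{with}\;0\leq u\leq1\Big\}.$$
The field $q(\cdot,r)$ is stationary, its value at $z$ depends only upon the coefficients in $B_{Kr}(z)$, and every solution in $B_{Kr}(z)$ satisfies
\begin{equation}\label{qosc}
\osc_{B_r(z)}u\leq(1-q(z,r))\osc_{B_{Kr}(z)}u.
\end{equation}
The next proposition is the linear recursion. Its two terms correspond to the two attempts to meet.

\begin{prop}\label{gain}
Assume (\ref{steady}). Let $r=K\ell$ and $s=Kr/4$, and let $g$ be measurable with $0\leq g\leq\frac14$ and $g\leq q(\cdot,\ell)$ on $\R^d$. If $\cE(z,Kr)\leq\delta_1:=\frac12\delta_0K^{-d-1}$, then
$$q(z,r)\geq\tfrac23\left(M_sg+M_s^2g\right)(z).$$
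\end{prop}

\begin{proof}
Let $0\leq u\leq1$ be a solution in $B_{Kr}(z)=B_{4s}(z)$. For $w\in B_{2s}(z)$, inequality (\ref{qosc}) gives
\begin{equation}\label{attempt}
F_\ell(w)\geq g(w)+(1-g(w))F_r(w)\geq g(w)+\tfrac34F_r(w).
\end{equation}
By (\ref{mono}), Proposition \ref{couple} applies at every $w\in B_s(z)$. With (\ref{attempt}), it yields $F_r(w)\geq\frac{19}{20}M_sg(w)$ at these points. Insert this bound into (\ref{attempt}) and apply Proposition \ref{couple} once more at $z$ to obtain
$$F_r(z)\geq\tfrac{19}{20}\left(M_sg+\tfrac34\cdot\tfrac{19}{20}M_s^2g\right)(z).$$
Since $\frac34(\frac{19}{20})^2>\frac23$, this completes the argument.
\end{proof}

Assume now (\ref{hom}). By Proposition \ref{Ezero}, there is a deterministic $r_0\geq1$ such that the stationary set
$$G=\{\,x\in\R^d\;:\;\cE(x,r)\leq\delta_1/2\;\;\textrm{for all}\;\;r\geq r_0\,\}$$
satisfies $\mathbb{P}(0\in G)\geq\frac12$. Define the scales
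$$r_j=K^jr_0\;\;\textrm{and}\;\;s_j=Kr_j/4.$$

\begin{prop}\label{bootstrap}
Assume (\ref{steady}) and (\ref{hom}). Then $\mathbb{E}\,q(0,r_j)\geq\frac18$ for all large $j$. Furthermore, almost surely and for every $\Lambda>0$, for all $j$ sufficiently large,
$$q(z,r_j)\geq\tfrac1{20}\;\;\textrm{whenever}\;\;\abs{z}\leq\Lambda r_j.$$
\end{prop}

\begin{proof}
Applying (\ref{localharnack}) to $u$ or $1-u$ provides a deterministic $t_0\in(0,\frac14]$ with $q(\cdot,r_0)\geq t_0$. Define
$$t_j=\min(\tfrac43t_{j-1},\tfrac14),\qquad N_j=\tfrac12(M_{s_j}+M_{s_j}^2),\qquad g_j=t_jN_j\cdots N_1\mathbf{1}_G.$$
The operator $N_j\cdots N_1$ is convolution with a probability measure supported in $B_{Kr_j}$. It will be shown by induction that
\begin{equation}\label{induct}
q(\cdot,r_j)\geq g_j\;\;\textrm{on}\;\;\R^d.
\end{equation}
This is clear for $j=0$, and at points where $g_j$ vanishes. If $j\geq1$ and $g_j(z)>0$, then there exists $x\in G$ with $\abs{x-z}\leq Kr_j$. By (\ref{mono}),
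$$\cE(z,Kr_j)\leq2\cE(x,2Kr_j)\leq\delta_1.$$
Proposition \ref{gain} therefore gives $q(z,r_j)\geq\frac43N_jg_{j-1}(z)\geq g_j(z)$, which proves (\ref{induct}).

For large $j$ the constant $t_j$ equals $\frac14$, and taking expectations in (\ref{induct}) proves the first claim. Since convolutions commute, for large $j$ and $\abs{z}\leq\Lambda r_j$,
$$g_j(z)\geq\tfrac18\inf_{\abs{w}\leq(\Lambda+1)r_j}M_{s_j}\mathbf{1}_G(w).$$
By the ergodic theorem, $\mathbf{1}_G(r_j\,\cdot)$ converges almost surely, weakly-$*$ in $L^\infty(\R^d)$, to $\mathbb{P}(0\in G)$. The convergence is uniform against compact subsets of $L^1(\R^d)$, so the right side has a limit which is at least $\frac1{16}$.
\end{proof}

It is now possible to approximate an arbitrary solution, whose boundary values have no modulus of continuity, by a harmonic function. Define
$$\cD(R)=\cE(0,R)+\sup_u\inf_h\norm{u-h}_{R/2},$$
where $u$ ranges over the solutions in $B_R$ with $\norm{u}_R\leq1$ and $h$ over the functions harmonic in $B_{R/2}$.

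\begin{prop}\label{approx}
Assume (\ref{steady}) and (\ref{hom}). Let $r_0\leq\rho\leq R/4$, and suppose that $q(z,r_j)\geq\frac1{20}$ whenever $\abs{z}\leq R/2$ and $\rho\leq r_j\leq R$. Then, for some $\alpha_0=\alpha_0(d)>0$,
\begin{equation}\label{Dbound}
\cD(R)\leq C(\rho/R)^{\alpha_0}+C(R/\rho)\,\cE(0,R).
\end{equation}
In particular, almost surely, $\cD(R)\to0$ as $R\to\infty$.
\end{prop}

\begin{proof}
Let $\norm{u}_R\leq1$. Iterating (\ref{qosc}) gives $\osc_{B_\rho(z)}u\leq C(\rho/R)^{\alpha_0}$ for $\abs{z}\leq R/2$. On $\overline{B}_{R/2}$, the function $f=u*\psi_\rho$ is therefore within $C(\rho/R)^{\alpha_0}$ of $u$, and it has Lipschitz constant $C/\rho$. For $B=B_{R/2}$ and $y\in B$,
$$\abs{u(y)-h_{B,f}(y)}\leq E_y\abs{u-f}(X_{\tau_B})+\abs{E_yf(X_{\tau_B})-h_{B,f}(y)},$$
which proves (\ref{Dbound}). For the final claim, take $\rho=tR$, use Propositions \ref{Ezero} and \ref{bootstrap}, and let $R\to\infty$ and then $t\to0$.
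\end{proof}

\section{The Invariant Cone and Proof of Theorem \ref{main1}}\label{liouville}

This section is deterministic. Fix an environment for which $\cD(R)\to0$ and an integer $k\geq0$. Let $\Pi_r=\Pi_r^k$ be the orthogonal projection of $L^2(B_{r/2})$ onto $\cP_k$, and let
$$e_r(u)=\inf_{p\in\cP_k}\norm{u-p}_r.$$
Homogeneous harmonic polynomials of different degrees are orthogonal, so the projection of a harmonic function is its Taylor polynomial. For $p\in\cP_k$, the solution $u_p$ in $B_r$ with boundary values $p$ satisfies
\begin{equation}\label{up}
\norm{u_p-p}_r\leq C\cD(r)\norm{p}_r,
\end{equation}
since $p$ has Lipschitz constant $C\norm{p}_r/r$ on $B_r$.

\begin{prop}\label{onestep}
There exists $C_1=C_1(d,k)\geq2$ such that, for $0<\theta\leq\frac14$, $p\in\cP_k$ and every solution $u$ in $B_r$ with $\cD(r)\leq1$,
$$\theta^k\norm{p}_r\leq C_1\norm{p}_{\theta r},\qquad\norm{u-\Pi_ru}_r\leq C_1e_r(u),$$
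and
\begin{equation}\label{step}
\norm{u-\Pi_ru}_{\theta r}\leq C_1\left(\theta^{k+1}e_r(u)+\cD(r)\norm{u}_r\right).
\end{equation}
\end{prop}

\begin{proof}
The first two bounds follow from scaling and the equivalence of norms on $\cP_k$. For the third, let $p$ attain $e_r(u)$, so that $\norm{p}_r\leq2\norm{u}_r$. Approximate the solution $u-u_p$ by a harmonic function $h$ and use (\ref{up}). This gives
$$\norm{u-p-h}_{r/2}\leq C\cD(r)\norm{u}_r\;\;\textrm{and}\;\;\norm{h}_{r/2}\leq e_r(u)+C\cD(r)\norm{u}_r.$$
Therefore $\norm{(u-\Pi_ru)-(h-\Pi_rh)}_{r/2}\leq C\cD(r)\norm{u}_r$. Finally, $\norm{h-\Pi_rh}_{\theta r}\leq C\theta^{k+1}\norm{h}_{r/2}$ by Taylor's theorem.
\end{proof}

Let $\mu=(2C_1)^{-1}$, and call $u$ \emph{flat} at scale $r$ if $e_r(u)\leq\mu\norm{u}_r$. Flatness implies
\begin{equation}\label{flat}
\norm{\Pi_ru}_r\geq\tfrac12\norm{u}_r.
\end{equation}

\begin{prop}\label{cone}
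Let $\eta\in(0,\frac12)$, and let $\theta>0$ be sufficiently small depending upon $d$, $k$ and $\eta$. Suppose that $\cD(r)\leq\theta^{k+2}$ for $r\geq R_0$, and set $R_j=\theta^{-j}R_0$. Then each $\Pi_{R_j}$ maps $\cH_k$ bijectively onto $\cP_k$, and every $\phi\in\cH_k$ is flat at each scale $R_j$, with
\begin{equation}\label{growth}
\norm{\phi}_{R_{j+1}}\leq(2/\mu)\theta^{-k}\norm{\phi}_{R_j}\leq\theta^{-k-\eta}\norm{\phi}_{R_j}.
\end{equation}
Furthermore, every solution $u$ in $B_R$ admits $\phi\in\cH_k$ such that, for $C=C(d,k,\eta,\theta)$,
\begin{equation}\label{excess}
\norm{u-\phi}_r\leq C(r/R)^{k+1-\eta}\norm{u}_R\;\;\textrm{for all}\;\;R_0\leq r\leq R.
\end{equation}
\end{prop}

\begin{proof}
\emph{The Cone:} Take $\theta\leq\mu^2/2$ with $\theta^\eta\leq\mu/2$. If a solution $u$ is flat at scale $r\geq R_0$, then Proposition \ref{onestep} and (\ref{flat}) give
$$\norm{u-\Pi_ru}_{\theta r}\leq\theta^{k+1}\norm{u}_r\;\;\textrm{and}\;\;\norm{\Pi_ru}_{\theta r}\geq\mu\theta^k\norm{u}_r.$$
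Hence $\norm{u}_{\theta r}\geq\frac\mu2\theta^k\norm{u}_r$ and $e_{\theta r}(u)\leq(2\theta/\mu)\norm{u}_{\theta r}$. In particular, $u$ is flat at scale $\theta r$.

\emph{Existence:} The solutions $u_p$ in $B_{R_J}$ form a space $V_J$ of dimension $N=\dim\cP_k$. By (\ref{up}), for small $\theta$, they are flat at scale $R_J$. They are therefore flat at every scale $R_j$ with $j\leq J$, and satisfy (\ref{growth}) for $j<J$. In particular, $\norm{\cdot}_{R_0}$ is a norm on $V_J$. Choose an Auerbach basis $v_1,\ldots,v_N$ for this norm, so that
$$\max_i\abs{c_i}\leq\Big\lVert\sum_ic_iv_i\Big\rVert_{R_0}\leq\sum_i\abs{c_i}.$$
By (\ref{growth}) and the Schauder estimates, these bases converge locally uniformly along a subsequence as $J\to\infty$. The limits span an $N$-dimensional space $V$ of solutions on $\R^d$, whose elements are flat at every scale $R_j$ and satisfy (\ref{growth}). Thus $V\subset\cH_k$. By (\ref{flat}) and (\ref{growth}), each $\Pi_{R_j}:V\to\cP_k$ is injective, and hence bijective.

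\emph{The Decay of the Excess:} Given a solution $v$ in $B_{R_j}$, choose $\phi_j\in V$ with $\Pi_{R_j}(v-\phi_j)=0$. By (\ref{flat}), $\norm{\phi_j}_{R_j}\leq C\norm{v}_{R_j}$ with $C=C(d,k)$. Then (\ref{step}) gives, for small $\theta$,
$$\norm{v-\phi_j}_{\theta R_j}\leq C\theta^{k+1}\norm{v}_{R_j}\leq\theta^{k+1-\eta}\norm{v}_{R_j}.$$
Let $R_J\leq R<R_{J+1}$. Beginning from $u_J=u$, use this step to define $u_{j-1}=u_j-\phi_j$ for $j=J,\ldots,1$, and let $\phi=\sum_{j=1}^J\phi_j$. Since $u-\phi=u_i-\sum_{j\leq i}\phi_j$, inequality (\ref{growth}) yields
$$\norm{u-\phi}_{R_i}\leq C\sum_{j=0}^i\Big(\frac{R_i}{R_j}\Big)^{k+\eta}\Big(\frac{R_j}{R_J}\Big)^{k+1-\eta}\norm{u}_R\leq C\Big(\frac{R_i}{R_J}\Big)^{k+1-\eta}\norm{u}_R,$$
because $\eta<\frac12$. Intermediate radii, including those between $R_J$ and $R$, are handled by monotonicity and (\ref{growth}). This proves (\ref{excess}) with $\phi\in V$.

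\emph{Conclusion:} Let $u$ be a solution on $\R^d$ with $\norm{u}_R=o(R^{k+1-\eta})$. Letting $R\to\infty$ in (\ref{excess}) shows that, on each $B_r$, the function $u$ agrees with an element of the finite-dimensional space $V$. That element does not depend upon $r\geq R_0$, since $\norm{\cdot}_{R_0}$ is a norm on $V$. Hence $u\in V$, and in particular $V=\cH_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Proposition \ref{approx}, almost surely $\cD(R)\to0$. Apply Proposition \ref{cone} with $\eta<\min(\alpha,1-\alpha)$. The elements of $\cH_k$ are $O(R^{k+\eta})$ by (\ref{growth}), and solutions which are $O(R^{k+\alpha})$ belong to $\cH_k$ by the last step of the proof. The dimension and the estimate are contained in the proposition.
\end{proof}

\section{The Exit Law in the Presence of Traps}\label{traps}

The remainder of the paper concerns the setting (\ref{iso}). The only input needed from \cite{SZ} is the following consequence of \cite[Theorem~1.1]{SZ} with H\"older exponent $\frac12$, see also \cite[Section~3]{F}.

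\begin{thm}\label{sz}
If $\eta_0$ is sufficiently small, there exist $c_0>0$, $0<a\leq\frac1{2000d}$, scales $L_n\uparrow\infty$ with $\frac12L_n^{1+a}\leq L_{n+1}\leq2L_n^{1+a}$, and $\alpha_n\in[\frac1{2\nu},2\nu]$ for which the following holds. Set
$$\kappa_n=\exp(c_0(\log\log L_n)^2)\;\;\textrm{and}\;\;\abs{f}_n=\norm{f}_{L^\infty(\R^d)}+L_n^{1/2}[f]_{C^{0,1/2}(\R^d)},$$
and let $\mathcal{N}$ be a standard Gaussian vector. With probability at least $1-L_n^{-100d}$, for all $\abs{y}\leq30\sqrt{d}L_n$, all $f$ and all $v\geq\kappa_nL_n$,
$$\abs{E_yf(X_{L_n^2})-Ef(y+\sqrt{\alpha_n}L_n\mathcal{N})}\leq L_n^{-5/64}\abs{f}_n\;\;\textrm{and}\;\;P_y\Big(\sup_{t\leq L_n^2}\abs{X_t-y}\geq v\Big)\leq e^{-v/(\kappa_nL_n)}.$$
\end{thm}

In \cite{F}, these controls are required throughout the domain. The next proposition allows them to fail in polynomially many places.

\begin{prop}\label{stretched}
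Assume (\ref{iso}) and let $\sigma_0=\frac1{5000}$. For all $r$ sufficiently large,
$$\mathbb{P}\left(\cE(0,r)>r^{-\sigma_0}\right)\leq\exp(-r^{\sigma_0}).$$
\end{prop}

\begin{proof}
Choose $n$ with $L_n^{1+1/200}\leq r<L_{n+1}^{1+1/200}$, and write $L=L_n$, $\kappa=\kappa_n$ and $\lambda=r/L$. For large $r$,
$$L^{1/200}\leq\lambda\leq L^{1/100}.$$
Every power of $\kappa$ is eventually smaller than every positive power of $\lambda$, and $e^{-\kappa}$ is smaller than every power of $L^{-1}$.

\emph{The Regular Points:} For the diffusion beginning from $y$, let $Z$ be its displacement at time $L^2\wedge\tau_{B_{\kappa^2L}(y)}$. Call $y$ \emph{regular} if
$$\abs{E_yZ}\leq L^{1-1/20}\;\;\textrm{and}\;\;\abs{E_y(Z\otimes Z)-\alpha_nL^2I}\leq L^{2-1/20}.$$
This property depends only upon the coefficients in $B_{\kappa^2L}(y)$. Apply Theorem \ref{sz} to the monomials of degree one and two in $(\cdot-y)/L$, multiplied by a cutoff equal to one on $B_{\kappa^2L}(y)$ and supported in $B_{2\kappa^2L}(y)$. These functions have $\abs{f}_n\leq C\kappa^4$, and the cutoff and stopping produce errors of at most $C\kappa^4e^{-\kappa}$. So, on the event of the theorem, every $\abs{y}\leq30\sqrt{d}L$ is regular.

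Suppose that $y$ is regular, that $w\geq L$, and that $\abs{D^ig}\leq mw^{-i}$ on $B_{\kappa^2L}(y)$ for $i=1,2,3$. Since $L^{-1/20}\leq\lambda^{-5}$, Taylor's theorem gives
\begin{equation}\label{taylor}
\left|E_yg(y+Z)-g(y)-\tfrac12\alpha_nL^2\Delta g(y)\right|\leq Cm\left(\lambda^{-5}(L/w)+\kappa^6(L/w)^3\right).
\end{equation}

Call a cube $x+[0,L)^d$ with $x\in L\mathbb{Z}^d$ \emph{bad} if it contains a point which is not regular. Each cube is bad with probability at most $L^{-100d}$. The cubes split into at most $C\kappa^{2d}$ classes within which these events are independent. For $N=\lfloor\lambda^{1/20}\rfloor$, the probability that more than $N$ bad cubes meet $B_r$ is therefore at most
$$C\kappa^{2d}\left(C\lambda^dL^{-100d}\right)^{N/(C\kappa^{2d})}\leq\exp(-r^{\sigma_0}).$$
Henceforth, fix an environment in which at most $N$ bad cubes meet $B_r$, and let $x_i$ be their corners.

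\emph{The Discrete Approximation:} Let $\rho=\lambda^{3/4}L$, and define the Newtonian potential
$$W(x)=\sum_i\left(\frac{\rho}{\abs{x-x_i}}\right)^{d-2}.$$
A point of $B_r$ with $W<1$ is at distance more than $\rho$ from every $x_i$, and is therefore regular. The set $\{W\geq\frac12\}$ is covered by the closed balls of radius $2N\rho$ about the $x_i$, so its connected components have diameter at most
$$\ell:=4N^2\rho\leq4\lambda^{17/20}L.$$

Fix a ball $B=B_s(z)\subset B_r$ and a starting point $y\in B$. Define stopping times $T_0=0<T_1<\cdots$ and $Y_j=X_{T_j}$ as follows. If $W(Y_j)<1$, the process makes a \emph{free step}, which ends after time $L^2$ or upon leaving $B_{\kappa^2L}(Y_j)$, whichever happens first. Otherwise it makes a \emph{passage}, which ends when $W(X_t)\leq\frac12$. Both kinds of step end almost surely, and throughout either one the process remains within $\ell$ of $Y_j$.

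Let $J=\min\{j:T_j\geq\tau_B\}$, so that the step during which the process exits $B$ is allowed to finish. Then $Y_j\in B$ for $j<J$, and $\abs{Y_J-X_{\tau_B}}\leq2\ell$. Let $n_f$ and $n_p$ be the expected numbers of free steps and of passages among the first $J\wedge j_0$ steps, for an arbitrary integer $j_0$.

By (\ref{taylor}) with $m=Cr^2$ and $w=r$, a free step increases $\abs{Y_j}^2$ by at least $cL^2$ in conditional expectation. A passage changes it by at most $Cr^2$. Hence
$$n_f\leq C\lambda^2(1+n_p).$$
During a free step $W$ remains below $2$, and it is harmonic with $\abs{D^iW}\leq C\rho^{-i}$ in the relevant ball. By (\ref{taylor}), such a step increases $W\wedge2$ by at most $C\kappa^6\lambda^{-9/4}$ in conditional expectation. A passage decreases $W\wedge2$ by at least $\frac12$. Hence
$$n_p\leq4+C\kappa^6\lambda^{-9/4}n_f.$$
Together, for large $r$, these inequalities give
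\begin{equation}\label{counts}
n_p\leq C\;\;\textrm{and}\;\;n_f\leq C\lambda^2.
\end{equation}
Letting $j_0\to\infty$ shows that $J$ is finite and that (\ref{counts}) holds for the first $J$ steps.

\emph{The Inflated Domain:} Let $\mathrm{Lip}(f)\leq1$ with $f(z)=0$. The function $h_0=h_{B,f}$ satisfies $\abs{h_0}\leq r$ and $\abs{h_0(x)-h_0(x')}\leq C(r\abs{x-x'})^{1/2}$ on $\overline{B}$. Let $w=\lambda^{-1/10}r$, so that $\ell/w\leq4\lambda^{-1/20}$, and define
$$h(x)=h_0\Big(z+\frac{s}{s+2w}(x-z)\Big).$$
Then $h$ is harmonic in $B_{s+2w}(z)$, with $\abs{D^ih}\leq Crw^{-i}$ on $B_{s+w}(z)$ and $\abs{h-h_0}\leq Cr\lambda^{-1/20}$ on $\overline{B}$.

By (\ref{taylor}) and (\ref{counts}), the free steps contribute at most $Cr\kappa^6\lambda^{-7/10}$ to $\abs{E_yh(Y_J)-h(y)}$. The passages contribute at most $Cr\ell/w$, and the same quantity bounds $\abs{h(Y_J)-h(X_{\tau_B})}$. Since $h_0=f$ on $\partial B$,
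$$\abs{E_yf(X_{\tau_B})-h_0(y)}\leq Cr\lambda^{-1/20}\leq r^{1-\sigma_0}.$$
Because $B$, $y$ and $f$ were arbitrary, this completes the argument.
\end{proof}

Together with (\ref{mono}) and the Borel--Cantelli lemma, Proposition \ref{stretched} recovers (\ref{hom}). The results of Sections \ref{oscillation} and \ref{liouville} therefore apply.

\section{The Quantitative Estimate}\label{quant}

The first step is to make Propositions \ref{bootstrap} and \ref{approx} quantitative. Finite range dependence now takes the place of the ergodic theorem.

\begin{prop}\label{minimal}
Assume (\ref{iso}). There exist $\sigma\in(0,1)$ and a random variable $\cX_0\geq r_0$ satisfying (\ref{tail}) such that, for all $\rho\geq\cX_0$ and $\abs{z}\leq\rho^{10}$,
$$\cE(z,\rho)\leq\rho^{-\sigma},\qquad\cD(\rho)\leq\rho^{-\sigma},\qquad\textrm{and}\quad q(z,\rho)\geq\tfrac1{20}\;\;\textrm{if}\;\;\rho\in\{r_j\}_{j\geq0}.$$
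\end{prop}

\begin{proof}
Let $\ell_j$ be the smallest of the scales $r_i$ with $r_i\geq r_j^{1-\sigma_0/(2d+2)}$. Let $E_j$ be the event that, for every $z\in\mathbb{Z}^d$ with $\abs{z}\leq2r_{j+1}^{10}$,
$$\cE(z,2Kr_j)\leq r_j^{-\sigma_0}\;\;\textrm{and}\;\;M_{s_j}q(\cdot,\ell_j)(z)\geq\tfrac1{10}.$$
For large $j$, the average in the second condition has mean at least $\frac18$ by Proposition \ref{bootstrap}. Splitting the annulus along cubes of side $3K\ell_j$ writes it as $2^d$ sums of independent terms. Each sum has at most $C(r_j/\ell_j)^d$ terms, of size at most $C(\ell_j/r_j)^d$. By Hoeffding's inequality, the condition fails with probability at most $C\exp(-c(r_j/\ell_j)^d)$. With Proposition \ref{stretched} and a union bound, $\mathbb{P}(\Omega\setminus E_j)\leq C\exp(-r_j^c)$.

Suppose that $j$ is large and that $E_j$ occurs. Let $r_j\leq\rho\leq r_{j+1}$, and let $z\in\R^d$ satisfy $\abs{z}\leq\rho^{10}$. Comparison with the nearest lattice point gives $\cE(z,\rho)\leq C\rho^{-\sigma_0}$ by (\ref{mono}), and also $M_{s_j}q(\cdot,\ell_j)(z)\geq\frac1{11}$. Moreover,
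$$(r_j/\ell_j)^{d+1}\cE(z,2s_j)\leq Cr_j^{-\sigma_0/2}\leq\delta_0.$$
Proposition \ref{couple} and the bound $F_{\ell_j}\geq q(\cdot,\ell_j)$ therefore give $q(z,r_j)\geq\frac{19}{20}\cdot\frac1{11}\geq\frac1{20}$.

Let $j_*$ be the least index such that $E_j$ occurs for every $j\geq j_*$. For $R\geq\max(r_{j_*}^2,C)$, inequality (\ref{Dbound}) with $\rho=R^{1-\sigma_0/2}$ gives $\cD(R)\leq CR^{-c}$. The claim follows with $\cX_0=\max(r_{j_*}^2,C)$, for $C$ large and $\sigma$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\cX=\cX_0$. Fix $k$ and $\eta=\frac14$, and choose $\theta$ admissible in Proposition \ref{cone} for both $k$ and $k+1$. Let $R_0=\max(\cX,C_*)$ for a large deterministic $C_*$. The constants below do not depend upon $C_*$. For a harmonic polynomial $p$ with homogeneous parts $p^{(i)}$, write $\abs{p}_r=\sum_i\norm{p^{(i)}}_r$. On $\cP_{k+1}$ this norm is comparable to $\norm{p}_r$.

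\emph{The Polynomial Approximation:} For $0\neq\phi\in\cH_k$, let $a_j=e_{R_j}(\phi)/\norm{\phi}_{R_j}\leq1$. Inequalities (\ref{step}) and (\ref{growth}), together with $\theta\leq\mu^2/2$, give $a_j\leq\frac12a_{j+1}+CR_j^{-\sigma}$. Hence $a_j\leq CR_j^{-\sigma}$. Using (\ref{flat}) and (\ref{growth}), the polynomials $p_j=\Pi_{R_j}\phi$ then satisfy
\begin{equation}\label{drift}
\norm{\phi-p_j}_{R_j}+\abs{p_{j+1}-p_j}_{R_j}\leq CR_j^{-\sigma}\abs{p_j}_{R_j}.
\end{equation}
It follows that $\abs{p_{j+1}}_{R_{j+1}}\leq\theta^{-k}(1+CR_j^{-\sigma})\abs{p_j}_{R_j}$, and therefore $\abs{p_j}_{R_j}=O(R_j^k)$. Returning to (\ref{drift}),
$$\norm{p_{j+1}^{(i)}-p_j^{(i)}}_1=O(R_j^{k-i-\sigma}).$$
So $p_j^{(k)}$ converges, at rate $R_j^{-\sigma}$, to a homogeneous harmonic polynomial $p$, while $\norm{p_j^{(i)}}_{R_j}=O(R_j^{k-\sigma})$ for $i<k$. Thus $\norm{\phi-p}_R=O(R^{k-\sigma})$, and this determines $p$.

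For $k\geq1$, Theorem \ref{main1} shows that the linear map $\phi\mapsto p$ has kernel $\cH_{k-1}$. By counting dimensions, it is onto. Since $\cH_0$ consists of the constants, this proves (1).

\emph{The Sharp Exponent:} Let $u$ be a solution in $B_R$, with $R_J\leq R<R_{J+1}$. By (\ref{excess}) for the degree $k+1$, there exists $\Phi\in\cH_{k+1}$ with $\norm{\Phi}_R\leq C\norm{u}_R$ and
\begin{equation}\label{Phi}
\norm{u-\Phi}_r\leq C(r/R)^{k+1}\norm{u}_R\;\;\textrm{for}\;\;R_0\leq r\leq R.
\end{equation}
Write $\Phi=\phi+\chi$, where $\phi\in\cH_k$ and $\Pi^k_{R_0}\chi=0$. Let $p_j=\Pi_{R_j}^{k+1}\chi$, and set $t_j=\norm{p_j^{(k+1)}}_{R_j}$ and $b_j=\abs{p_j}_{R_j}-t_j$. Then $b_0=0$, and (\ref{drift}) for the degree $k+1$ gives
$$t_{j+1}\geq\theta^{-k-1}\left(t_j-CR_j^{-\sigma}(t_j+b_j)\right)\;\;\textrm{and}\;\;b_{j+1}\leq\theta^{-k}\left(b_j+CR_j^{-\sigma}(t_j+b_j)\right).$$
For large $C_*$, induction shows that $b_j\leq t_j$ and $t_{j+1}\geq\theta^{-k-1}(1-2CR_j^{-\sigma})t_j$. Consequently, for $j\leq J$,
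$$\norm{\chi}_{R_j}\leq Ct_j\leq C(R_j/R_J)^{k+1}t_J.$$
Since $\phi$ is within $CR_J^{-\sigma}\norm{\phi}_{R_J}$ of $\cP_k$ on $B_{R_J}$,
$$t_J\leq C\norm{\Phi}_{R_J}+CR_J^{-\sigma}\norm{\phi}_{R_J}\leq C\norm{\Phi}_{R_J}+CR_J^{-\sigma}t_J.$$
For large $C_*$ this implies $t_J\leq C\norm{u}_R$. With (\ref{growth}) and (\ref{Phi}), the estimate in (2) follows for $R_0\leq r\leq R$.

Because $R_0\leq C_*\cX$, enlarging $C_k$ extends it to $\cX\leq r\leq R$, with $\phi=0$ if $R<R_0$. The final assertion follows by letting $R\to\infty$, as in the proof of Proposition \ref{cone}.
\end{proof}

\begin{cor}\label{corrector}
Assume (\ref{iso}). Almost surely, for each unit vector $e$, there exists a unique strictly sublinear $\phi_e$ with $\phi_e(0)=0$ such that $e\cdot x+\phi_e(x)$ solves (\ref{eq}). Its gradient is stationary, and
$$\norm{\phi_e}_R=O(R^{1-\sigma})\;\;\textrm{and}\;\;\abs{D\phi_e(0)}\leq C\cX.$$
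\end{cor}

\begin{proof}
Existence and the growth bound follow from Theorem \ref{main2}(1). Uniqueness follows from Theorem \ref{main2}(2) with $k=0$, and it implies stationarity. The same estimate and the Schauder estimates give $\abs{Du(0)}\leq C\cX\norm{u}_R/R$ for every solution in $B_R$ with $R\geq\cX$. Applied to $e\cdot x+\phi_e$, this proves the gradient bound. It also identifies $e+D\phi_e(0)$ as the limit of the gradients of the Dirichlet solutions in $B_R$ with data $e\cdot x$, which proves measurability.
\end{proof}

\section{The Harnack Inequality and Proof of Theorem \ref{main3}}\label{section_harnack}

Proposition \ref{minimal} gives no information about small scales far from the origin. The classical doubling argument will therefore be stopped at the scale $R^{1/3}$ and completed using (\ref{localharnack}).

\begin{prop}\label{doubling}
Let $c\in(0,1)$ and $C_2,\Lambda,m\geq1$. There exists $T$ with the following property. Let $R\geq T$ and $v:\overline{B}_{3cR}(x)\to[0,\infty)$, and suppose that every $z\in B_{2cR}(x)$ satisfies the following two conditions.
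\begin{enumerate}
\item $v(z)\leq\exp(C_2R^{1/3})$.
\item If $R^{1/3}\leq\rho\leq cR/\Lambda$ and $v(z)>C_2(R/\rho)^m$, then $v(z')\geq2v(z)$ for some $\abs{z'-z}\leq\Lambda\rho$.
\end{enumerate}
Then $v\leq T$ on $B_{cR}(x)$.
\end{prop}

\begin{proof}
Let $\rho_j=\max(R^{1/3},R(2C_2/(2^jT))^{1/m})$. For large $T$,
$$\sum_{0\leq j\leq\sqrt{R}}\Lambda\rho_j\leq2\Lambda R^{5/6}+CRT^{-1/m}<cR.$$
If $z_0\in B_{cR}(x)$ and $v(z_0)>T$, then (2) produces points $z_j\in B_{2cR}(x)$ with $\abs{z_{j+1}-z_j}\leq\Lambda\rho_j$ and $v(z_j)>2^jT$ for all $j\leq\sqrt{R}$. For large $T$ this contradicts (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
\emph{The Interior Estimate:} Let $R\geq\max(\cX_0^3,C)$ and $\abs{x}\leq R^3$, and let $v$ be a positive solution in $B_R(x)$ with $v(x)=1$. Proposition \ref{minimal} applies at every center $z\in B_R(x)$ and every scale $\rho\geq R^{1/3}$. By iterating (\ref{qosc}), there exists $\Lambda=\Lambda(d)$ such that
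\begin{equation}\label{quarter}
\osc_{B_\rho(z)}v\leq\tfrac14\osc_{B_{\Lambda\rho}(z)}v\;\;\textrm{whenever}\;\;\rho\geq R^{1/3}\;\;\textrm{and}\;\;B_{\Lambda\rho}(z)\subset B_R(x).
\end{equation}

Let $z\in B_{R/20}(x)$, $R^{1/3}\leq\rho\leq R/10$ and $y\in B_{2\rho}(z)\setminus B_\rho(z)$. The boundary of $B=B_{\abs{y-z}}(y)\subset B_{4\rho}(z)$ passes through $z$. Testing the exit law from $B$ against $(1-\abs{\cdot-z}/\rho)_+$ gives
$$P_y(X_{\tau_B}\in B_\rho(z))\geq c-4\cE(z,4\rho)\geq c/2.$$
Hence $\inf_{B_\rho(z)}v\leq C\inf_{B_{2\rho}(z)}v$. Doubling $\rho$ until the ball contains $x$ shows that, for some $C,m\geq1$,
\begin{equation}\label{inf}
\inf_{B_\rho(z)}v\leq C(R/\rho)^m.
\end{equation}

Condition (1) of Proposition \ref{doubling}, with $c=\frac1{40}$, follows from (\ref{localharnack}) and (\ref{inf}) with $\rho=R^{1/3}$. If $v(z)$ exceeds twice the right side of (\ref{inf}), then $\osc_{B_\rho(z)}v\geq v(z)/2$, and (\ref{quarter}) gives $\sup_{B_{\Lambda\rho}(z)}v\geq2v(z)$. This is condition (2). Therefore
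\begin{equation}\label{local}
\sup_{B_{R/40}(x)}v\leq Tv(x).
\end{equation}
A chain of balls now proves (\ref{harnack}) with $\cX=C\cX_0^3$, after decreasing $\sigma$ in (\ref{tail}). Applying (\ref{harnack}) to $u-\inf u$ and letting $R\to\infty$ shows that nonnegative solutions on $\R^d$ are constant.

\emph{The Boundary Estimate:} Let $R\to\infty$ along a sequence, and let $z_R\in\partial B_R$ satisfy $z_R/R\to z$. Let $u$ be a nonnegative solution in $B_R$, with $u(0)=1$, whose boundary values are supported in $B_1(z_R)$. Extend $u$ by zero outside $\overline{B}_R$. It will be shown that
\begin{equation}\label{martin}
u(R\,\cdot)\to\Gamma(\cdot,z)\;\;\textrm{locally uniformly on}\;\;B_1.
\end{equation}

For large $R$, estimate (\ref{local}) applies to every ball in $B_R$ of radius at least $R^{1/3}$. A chain of such balls gives, for new constants $C,m\geq1$,
\begin{equation}\label{chain}
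u(y)\leq C\Big(\frac{R}{R-\abs{y}}\Big)^m\;\;\textrm{whenever}\;\;R-\abs{y}\geq R^{1/3}.
\end{equation}
By (\ref{chain}) and (\ref{quarter}), the functions $u(R\,\cdot)$ converge locally uniformly on $B_1$ along a subsequence. The limit $h$ has the mean value property because $\cE(0,R)\to0$. It is therefore a nonnegative harmonic function with $h(0)=1$.

Fix $z'\in\partial B_1\setminus\{z\}$ and let $c=\abs{z-z'}/10$. For large $R$, the boundary values of $u$ vanish in $B_{4cR}(Rz')$. Suppose that $p\in\partial B_R$, $\rho\geq R^{1/3}$ and $B_{3\rho}(p)\subset B_{4cR}(Rz')$, and let $y\in B_\rho(p)\cap B_R$. As in \cite{F}, no barrier is needed. A fixed proportion of the sphere $\partial B_{2\rho}(y)$ lies at distance at least $\rho/2$ outside $B_R$. Since $\cE(p,3\rho)$ is small, the diffusion exits $B_{2\rho}(y)$ at a point outside $B_R$ with probability at least some $c'=c'(d)>0$. On this event it has already crossed $\partial B_R$ at a point where $u$ vanishes. Therefore
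\begin{equation}\label{bdecay}
\sup_{B_\rho(p)}u\leq(1-c')\sup_{B_{3\rho}(p)}u.
\end{equation}

Apply Proposition \ref{doubling} to $u$ with $x=Rz'$. Condition (1) follows from (\ref{chain}), (\ref{localharnack}) and (\ref{carleson}). If $\rho\geq R^{1/3}$ and $u(y)>C(R/\rho)^m$, then (\ref{chain}) places $y$ within $\rho$ of $\partial B_R$, and finitely many applications of (\ref{bdecay}) give condition (2). Hence $u\leq T$ on $B_{cR}(Rz')$, with $T$ independent of $R$.

Iterating (\ref{bdecay}) at $p=Rz'$ now shows that $h$ tends to zero at $z'$. Since $z'\neq z$ was arbitrary, the measure in the Poisson representation of $h$ is concentrated at $z$. Thus $h=\Gamma(\cdot,z)$, which proves (\ref{martin}).

\emph{Conclusion:} By compactness, (\ref{martin}) implies that
$$\int f\,d\pi_R(x,\cdot)=(1+o(1))\,\Gamma(x/R,z_R/R)\int f\,d\pi_R(0,\cdot),$$
uniformly over $\abs{x}\leq tR$, $z_R\in\partial B_R$ and continuous $f\geq0$ supported in $B_1(z_R)$. On the support of such an $f$, the kernel $\Gamma(x/R,\cdot/R)$ varies by a factor $1+O(1/R)$. A partition of unity therefore yields (\ref{poisson}) with an arbitrary continuous $f\geq0$ in place of the indicator of $E$. The statement for Borel sets follows from the regularity of the measures.
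\end{proof}

\end{document}
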